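# Plexes in all large Latin squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $k$-plex in a Latin square is a set of cells containing each row, column and symbol exactly $k$ times. It has been open whether every Latin square of large order $n$ has a $k$-plex for even one value $0<k<n$. We prove that it has one for every even $k$ with $(\log n)^{16}\le k\le n-(\log n)^{16}$, and for every $k$ in this range when $n$ is odd.

## 1. Introduction

The basic existence conjecture for plexes is the following.

**Conjecture.** Every Latin square of order $n$ has a $k$-plex for each $0\le k\le n$ such that $k$ is even or $n$ is odd.

The even case was conjectured by Wanless [13]. The full statement follows from a partition conjecture attributed to Rodney, and is recorded in [5, Conjecture 13]. The case $k=1$ is Ryser's conjecture, and $k=2$ is Rodney's duplex conjecture. The parity condition is needed, since the table of a cyclic group of even order has no $k$-plex with $k$ odd [13].

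**Previous results.** The conjecture is known for small orders [13], and for group tables by work of Vaughan-Lee and Wanless [12] together with the proof of the Hall–Paige conjecture (see [3]). It holds for almost all Latin squares, since Bowtell and Montgomery [2] showed that these decompose into transversals.

For arbitrary Latin squares, only relaxations were known. Montgomery [9] found partial transversals with $n-1$ cells for large $n$. Pula [10] proved the analogue of the conjecture in which cells may have arbitrary integer weights, including negative ones. He also pointed out that a much weaker question was open: *does every Latin square have a $k$-plex for some $0<k<n$?*

**New results.** We answer this question for all large $n$, and prove the conjecture for all but polylogarithmically many values of $k$.

**Theorem 1.** There is $n_0$ such that the following holds. Let $L$ be a Latin square of order $n\ge n_0$, and let $k$ be an integer with
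$$(\log n)^{16}\le k\le n-(\log n)^{16}.$$
If $k$ is even or $n$ is odd, then $L$ has a $k$-plex.

In the remaining parity case, every obstruction is close to the classical one.

**Theorem 2.** Suppose that $k$ is in the above range and $L$ has no $k$-plex. Then the rows, columns and symbols can be labelled by $\mathbb Z/2$ so that each label is given to $(1/2+o(1))n$ of each, and the three labels sum to zero in all but $o(n^2)$ cells.

**Corollary 3.** If $n$ is large and divisible by $4$, then every frequency square of order $n$, of any type, has an orthogonal mate of type $(n;n/2)$.

Indeed, by König's theorem the symbols of a frequency square can be split to give a Latin square. The indicator array of an $(n/2)$-plex is then the required mate. Corollary 3 was known for binary squares, and it fails for every $n\equiv2\pmod 4$ [4].

Our method does not reach bounded $k$, so it does not prove Ryser's or Rodney's conjecture.

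**Method.** Cavenagh, Mammoliti and Wanless [6] build orthogonal mates by expressing exact balance in terms of lattice points in a dilated polytope. The decomposition they need exists once the dilation is large compared with the dimension. For a plex, the dilation is about $k$, but there are $3n$ constraints. We reduce the difficult part of the problem to dimension $O(\log n)$. There we apply the argument behind the integer decomposition property: write a point as a combination of few generators and round the coefficients.

Section 3 finds a subsystem $H$, containing almost all cells, in which small errors can be absorbed. Section 4 uses the polytope argument to choose the cells outside $H$. Section 5 completes the plex.

We also use the absorption method [11], the lattice view of divisibility obstacles [8], Beck–Fiala rounding [1] and Pula's signed duplex [10]. The idea of exploiting approximate group structure in an arbitrary Latin square comes from Montgomery [9].

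## 2. Notation and tools

Throughout, $n$ is large and $\ell=\lceil10\log_2n\rceil$. Thus $2^\ell>n^2$ and $\ell^{15}=o(k)$. All asymptotic estimates are uniform in $L$ and $k$.

Let $V=R\cup C\cup S$ consist of the rows, columns and symbols. We call its elements *vertices*, and $R,C,S$ the *classes*. A cell is a triple $\{r,c,s\}$. Two vertices in different classes lie in exactly one cell.

We identify sets with their indicator vectors, and define a linear map $\partial$ by $\partial\{r,c,s\}=r+c+s$. A $k$-plex is then a set $K$ of cells with $\partial K=k\mathbf 1$.

We write $\|x\|$ for the $\ell_1$-norm, $|x|$ for the coordinatewise absolute value, and $\Delta(Y)$ for the maximum vertex degree of a set $Y$ of cells. A vector is *on* a set if its support lies in that set. It is *simple* if its entries lie in $\{0,\pm1\}$. A vector in $\mathbb R^V$ is *balanced* if its three class sums are equal. Every $\partial x$ is balanced.

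A subset of an abelian group is *dissociated* if its subset sums are distinct. If $D$ is a maximal dissociated subset of $Q$, then every element of $Q$ is a $\{0,\pm1\}$-combination of $D$.

We use the following form of Beck–Fiala rounding.

**Lemma 4.** Let $x\in[0,1]^J$ have an integer sum on each of some disjoint sets $P_i\subseteq J$. Let $A$ be a real matrix whose columns have norm at most $t$. Then some $x'\in\{0,1\}^J$ has the same sums on the $P_i$ and satisfies $\|A(x'-x)\|_\infty\le2t$.

*Proof.* Suppose $f>0$ coordinates are non-integral. Call a row active if the absolute values of its entries in these columns sum to more than $2t$. Fewer than $f/2$ rows are active, and at most $f/2$ sets $P_i$ contain a non-integral coordinate. We can therefore move the non-integral coordinates, preserving all active rows and all sums on the $P_i$, until another coordinate reaches $0$ or $1$. Repeat. Once a row is inactive, its value changes by at most $2t$ in total. ∎

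### Subsystems

A *subsystem* $H$ is obtained by deleting a set $X$ of vertices, all cells meeting $X$, and a further set $Y$ of cells. Its *defect* is $\max(|X|,\Delta(Y))$. Vertices outside $X$ are *good*. All our subsystems have defect $O(n/\ell)$, so each good vertex lies in $o(n)$ cells outside $H$.

Put $\Lambda=\partial\mathbb Z^H$ and
$$\operatorname{cost}(b)=\min\{\|z\|:z\in\mathbb Z^H,\ \partial z=b\},$$
with cost $\infty$ outside $\Lambda$. Cost is symmetric and subadditive.

Fix a cell $e_0\in H$. For a good vertex $v$, let $v^\circ$ be $v$ minus the vertex of $e_0$ in its class, and extend linearly. Then $b^\circ$ has zero class sums. If $b$ is balanced with class sum $\beta$, then $b^\circ=b-\beta\,\partial e_0$.

Let $v\ne v'$ be good vertices in one class, and let $p$ range over a second class. The cells $\{v,p,a\}$ and $\{v',p,a'\}$ satisfy
$$(v-v')-(a'-a)=\partial\big(\{v,p,a\}-\{v',p,a'\}\big).\tag{1}$$
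As $p$ varies, each of $a,a'$ runs through the third class, and both cells lie in $H$ for all but $o(n)$ choices. For these choices, we call the replacement of $v-v'$ by $a'-a$ a *transfer*.

A *state* is a vector $r-r'$, where $r,r'$ are good rows, possibly equal. There are at most $n^2$ states.

**Lemma 5.** Let $b$ be an integer vector on the good vertices with zero class sums. There are a state $w$ and $z\in\mathbb Z^H$ with $b-w=\partial z$ and $\|z\|\le4\|b\|$. If $\|b\|\le\sqrt n$, then $z$ can be chosen simple.

*Proof.* Write $b$ as a sum of $\|b\|/2$ differences within classes. Each becomes a state after at most one transfer.

Now consider adding nonzero states $r_1-r_1'$ and $r_2-r_2'$. If $r_1=r_2'$ or $r_1'=r_2$, their sum is a state. Otherwise, transfer them to symbol differences $s'-s$ and $s-s''$ with the same $s$; all but $o(n)$ symbols $s$ work. The four cells used are distinct: those with equal signs in (1) have different symbols, and those with opposite signs have different rows. At most one more transfer turns $s'-s''$ into a state.

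This uses at most eight cells per difference. If $\|b\|\le\sqrt n$, delete the cells used after each operation. This increases the defect by $O(\sqrt n)$ and makes $z$ simple. ∎

**Lemma 6.** Every state $w\in\Lambda$ can be joined to $0$ by a sequence of states with at most $6n$ steps, in which each consecutive difference has cost at most $\ell^2$.

*Proof.* For each $b$ as in Lemma 5 with $\|b\|\le4$, fix a state $\operatorname{red}(b)$ with $\operatorname{cost}(b-\operatorname{red}(b))\le16$, taking $\operatorname{red}(0)=0$. Fix a binary tree of depth $O(\ell)$ whose leaves are the good vertices.

Given any integer vector $b$ on the good vertices, label the tree as follows. At leaf $v$, start from $0$ and apply $x\mapsto\operatorname{red}(x+\operatorname{sgn}(b_v)v^\circ)$ exactly $|b_v|$ times. At an internal node, apply $\operatorname{red}$ to the sum of the children's labels. Let $\rho(b)$ be the root label, so $\rho(0)=0$.

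Adding $v$ to $b$ affects only the path from $v$ to the root. Induction along that path gives $\operatorname{cost}(\rho(b+v)-\rho(b)-v^\circ)=O(\ell)$. Hence
$$\operatorname{cost}\big(\rho(b+b')-\rho(b)-(b')^\circ\big)=O(\ell\|b'\|).$$
Write $w$ as a sum of vectors $\pm\partial e$ with $e\in H$, and apply $\rho$ to the partial sums. Since $\operatorname{cost}((\partial e)^\circ)\le2$, this joins $0$ to $\rho(w)$ by steps of cost $O(\ell)$. The same estimate gives $\operatorname{cost}(\rho(w)-w)=O(\ell)$.

To bound the length, form a graph on the ordered pairs of good rows, joining two pairs if the difference of their states has cost at most $\ell^2$. Every closed neighbourhood has size at least $n/2$. This is clear for pairs $(r,r)$, and follows from two transfers for other pairs. The closed neighbourhoods of every third vertex of a shortest path are disjoint. So a shortest path has at most $6n$ edges. ∎

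## 3. An absorber

We first find a subsystem in which every short configuration can be rerouted.

**Lemma 7.** There is a subsystem $H$ of defect at most $2n/\ell$ with the following property. Suppose that:

- $g$ is a simple vector on $H$ with $\|g\|\le\ell^6$;
- $X'$ is a set of at most $n/\ell^4$ vertices, disjoint from $\operatorname{supp}\partial g$;
- $Y'$ is a set of cells with $\Delta(Y')\le n/\ell^4$.

Then there is a simple vector $g'$ on $H$, avoiding $X'$ and $Y'$, with $\partial g'=\partial g$ and $\|g'\|\le\ell^2\|g\|$.

*Proof.* Start with the whole square. Whenever the property fails for some $g,X',Y'$, delete $X'$, $Y'$ and the cells of $g$. Each step increases the defect by at most $2n/\ell^4$. It suffices to show that $\ell^3$ steps cannot occur.

Suppose they do, and let $H^*$ be the resulting subsystem. For some $t$, there are $\ell^2$ steps with $t\le\|g\|<2t$. List their vectors in order as $g_1,\dots,g_{\ell^2}$. Let $H_i$ be the subsystem just after the step for $g_i$. The $g_i$ have disjoint supports outside $H^*$, and $g_j$ is on $H_i$ for $j>i$. The vertices in $\operatorname{supp}\partial g_i$ are good in $H_i$.

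We choose simple vectors $h_i$ on $H_i$, of norm $O(t)$, such that
$$w_i=\partial(g_i-h_i)$$
is a state of $H^*$. To do this, cancel each unit $\pm v$ of $\partial g_i$ using a cell of $H_i$ through $v$ whose other vertices are good in $H^*$. Use $O(t)$ cells of $H^*$ to make the class sums zero, and then apply Lemma 5. Only $\ell^{O(1)}$ cells are involved altogether, so all the $g_i$ and $h_i$ can be given disjoint supports.

Split the indices into $\ell$ groups of size $\ell$. For each set $P$ containing one index from each group, Lemma 5 gives a simple vector $z_P$ on $H^*$, avoiding the cells of all the $h_i$, such that $\|z_P\|\le8\ell$ and $\sum_{i\in P}w_i-\partial z_P$ is a state.

Give every cell an independent random sign. The expected number of $P$ for which $z_P$ agrees with these signs on its support is at least $\ell^\ell2^{-8\ell}>n^2$. So, for some choice of signs, two such sets $P\ne Q$ give the same state. Then $z_P-z_Q$ is simple and
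$$\sum_{j\in P}w_j-\sum_{j\in Q}w_j=\partial(z_P-z_Q).$$
Let $i=\min(P\triangle Q)$, say $i\in P$. The vector
$$g'=h_i+z_P-z_Q-\sum_{j\in P\setminus Q,\ j\ne i}(g_j-h_j)+\sum_{j\in Q\setminus P}(g_j-h_j)$$
is simple, is on $H_i$, and satisfies $\partial g'=\partial g_i$. Its norm is $O(\ell t)\le\ell^2\|g_i\|$. This contradicts the failure for $g_i$. ∎

Fix this $H$, with deleted vertex set $X$, for the rest of the paper. Order $V$ class by class. Call $b\in\mathbb Z^V$ *small* if its sum over every initial segment has absolute value at most $\ell^2$.

**Proposition 8.** There are disjoint sets $A^+,A^-\subseteq H$ with $\Delta(A^+\cup A^-)\le\ell^{15}$ such that every small $b\in\Lambda$ equals $\partial(D^+-D^-)$ for some $D^+\subseteq A^+$ and $D^-\subseteq A^-$.

*Proof.* We construct a fixed list of low-cost vectors that expresses every small $b\in\Lambda$, and then realise these vectors on disjoint cells.

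*A small generating set.* Choose a maximal set $I_0$ of good vertices such that no nontrivial $\{0,\pm1\}$-combination of the $a^\circ$, $a\in I_0$, has cost at most $16\ell$. Then $|I_0|<\ell$. Otherwise Lemma 5 would reduce $2^\ell$ subset sums to states at cost at most $8\ell$ each, and two of the states would coincide.

Put $I=I_0\cup e_0$. By maximality, each good vertex $v$ has an integer vector $\varphi(v)$ on $I$ such that both $\|\varphi(v)\|$ and $\operatorname{cost}(v-\varphi(v))$ are $O(\ell)$. Extend $\varphi$ linearly.

Let $M=10n$. For $a\in I$ and $0\le j\le M$, choose a cell $e_{a,j}\in H$ through $a$, using each cell at most $20$ times for a given $a$. Define $\Phi_j(w)$ by replacing each $a$ in $\varphi(w)$ with $a-\partial e_{a,j}$. Then
$$\operatorname{cost}(w-\Phi_j(w))=O(\ell\|w\|).\tag{2}$$
All values of $\Phi_j$ are on the set $W_j=\bigcup_{a\in I}(e_{a,j}\setminus\{a\})$. Each $W_j$ has size $O(\ell)$, and each vertex lies in $O(\ell)$ of these sets.

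*The list.* Let $v_1,\dots,v_m$ be the good vertices in order. For $1\le j\le M$, let $V_j$ be $W_{j-1}\cup W_j$, together with $v_j$ if $j\le m$. Choose a maximal dissociated set $\mathcal D_j$ among the vectors on $V_j$ of cost at most $\ell^4$. Any $\ell^2$ such vectors have at most $(6\ell^6+1)^{O(\ell)}<2^{\ell^2}$ subset sums. Hence $|\mathcal D_j|<\ell^2$.

Let $b\in\Lambda$ be small. Put $b_j=b(v_j)v_j$ for $j\le m$, and $b_j=0$ for $j>m$. We construct integer vectors $w_j$ on the good vertices with
$$w_0=w_M=0,\qquad\|w_j\|=O(\ell^2),\qquad\operatorname{cost}(w_{j-1}+b_j-w_j)=O(\ell^2).\tag{3}$$
Set $\sigma_0=0$. For $j\le m$, let $\sigma_j$ be a state obtained from $\sigma_{j-1}+b_j^\circ$ by Lemma 5. Put $p_j=b_1+\dots+b_j$ and $w_j=\sigma_j+p_j-p_j^\circ$. Since $b$ is small, the estimates in (3) hold for these $j$.

Summing the differences shows that $b-w_m\in\Lambda$, so $w_m\in\Lambda$. Also $w_m-\sigma_m=\beta\,\partial e_0$ with $|\beta|\le\ell^2$. Set $w_{m+1}=\sigma_m$, follow the sequence from Lemma 6 to $0$, and then stay at $0$. This proves (3).

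Now put
$$q_j=b_j+\Phi_{j-1}(w_{j-1})-\Phi_j(w_j).$$
These vectors sum to $b$. Each $q_j$ is on $V_j$, and has cost $O(\ell^3)$ by (2) and (3). It is therefore a $\{0,\pm1\}$-combination of $\mathcal D_j$.

Form a list containing $q$ and $-q$ for each $j$ and each $q\in\mathcal D_j$. We have shown that every small $b\in\Lambda$ is the sum of a sublist. The list has at most $20n\ell^2$ entries, and each vertex is in the support of $O(\ell^3)$ entries.

*Realising the list.* Each entry $q$ is the image under $\partial$ of a sum of at most $\ell^4$ signed cells. Apply Lemma 7 to these cells one at a time, avoiding the earlier replacements. This gives a simple $g$ on $H$ with $\partial g=q$ and $\|g\|\le\ell^6$.

Now process the entries in turn. Apply Lemma 7 to $g$, with $Y'$ the set of cells assigned to earlier entries. Let $X'$ consist of the vertices outside $\operatorname{supp}q$ having degree at least $60\ell^{14}$ in $Y'$. Assign the resulting vector $g'$, which has at most $\ell^8$ cells, to $q$.

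There are at most $60n\ell^{10}$ vertex–cell incidences in all, so $|X'|\le n/\ell^4$. Degrees never exceed $60\ell^{14}+O(\ell^3\ell^8)\le\ell^{15}$. Thus Lemma 7 applies at every step. Take $A^+$ and $A^-$ to be the positive and negative cells of the assigned vectors. ∎

## 4. The cells outside $H$

Call the cells outside $H$ *exceptional*. Let $G$ be the group of balanced integer vectors on the good vertices, modulo $\Lambda$. Write $[b]$ for the class of $b$. By Lemma 5, every element of $G$ is the class of a state, so $|G|\le n^2$.

A *$j$-certificate* is an integer vector $x$ on the exceptional cells such that $j\mathbf1-\partial x\in\Lambda$. In particular, $\partial x=j$ on $X$.

**Proposition 9.** Let $(\log n)^{16}\le k\le n/2$. Suppose that $k$ is even or $G/nG$ has odd order. Then there is a set $B$ of exceptional cells which is a $k$-certificate and has degree $o(k)$ at every good vertex.

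The proof occupies the rest of this section.

For $e\in H$, let $u_e$ be the set of exceptional cells meeting $e$. The sum of the complete row, column and symbol through $e$, minus $ne$, has degree $2$ at every vertex. This is Pula's construction [10]. It shows that $u_e$ is a $2$-certificate. Each cell belongs to $u_e$ for at most $3n$ choices of $e$.

For $U\subseteq H$, put
$$F(U)=\bigcup_{e\in U}u_e,\qquad y_U=\frac1{|U|}\sum_{e\in U}u_e.$$
Call $U$ *large* if $|U|=(1-o(1))n^2$. Call a cell *private at $v$* if $v$ is its only vertex in $X$. For large sets $U'\subseteq U$ and $y=y_U$, we have two facts.

**(F1)** Every entry of $y$ is at most $(3+o(1))/n$. Moreover, $\partial y=2$ on $X$, and $\partial y=o(1)$ at good vertices.

**(F2)** For each $v\in X$, the private cells at $v$ in $F(U')$ have total $y$-weight $2-o(1)$.

The first is immediate from the preceding remarks. For the second, each $u_e$ contains two cells through $v$. At most $|X|$ cells through $v$ are not private, and these affect only $o(n^2)$ choices of $e$.

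A real vector $m$ on the exceptional cells is *neutral* if $\partial m=0$ on $X$. If it is also integral, its *value* is $[\partial m]\in G$. A *move* is a simple neutral vector of norm at most $3$.

### Step 1. Coordinates in low dimension

There is a large set $U_0$ with the following property.

**(R)** If $U_1\subseteq U_0$ and $|U_0\setminus U_1|\le n^2/\ell^2$, then every move on $F(U_0)$ has the same value as some simple neutral vector on $F(U_1)$ of norm at most $3\ell$.

To see this, start with $U_0=H$. If (R) fails for $U_1$ and a move $m$, replace $U_0$ by the set of $e\in U_1$ for which $u_e$ avoids $\operatorname{supp}m$. This removes at most $n^2/\ell^2+9n$ elements.

Suppose there are $\ell$ failures, with moves $m_1,\dots,m_\ell$. These have disjoint supports. Since $2^\ell>|G|$, their values satisfy a nontrivial $\{0,\pm1\}$-relation. The earliest move in the relation then has the same value as a signed sum of later moves, contradicting its failure. So the process stops at a large set satisfying (R).

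Choose a maximal dissociated set $\gamma_1,\dots,\gamma_T$ among the values of moves on $F(U_0)$. Then $T<\ell$. For each $v\in X$, fix a private cell $f_v\in F(U_0)$ at $v$.

Each $f\in F(U_0)$ has a good vertex, so $f-\sum_{v\in f\cap X}f_v$ is a move. Write its value as $\sum_t\psi_t(f)\gamma_t$, where $\psi(f)\in\{0,\pm1\}^T$, and extend $\psi$ linearly. In a neutral combination the subtracted cells $f_v$ cancel. Hence
$$[\partial m]=\sum_{t=1}^T\psi_t(m)\gamma_t\quad\text{for every integer neutral }m\text{ on }F(U_0).\tag{4}$$

### Step 2. A lattice point near the dilated mean

Let $U\subseteq U_0$ be nonempty and put $y=y_U$. We claim that there is a weight function $\kappa:F(U)\to\mathbb R_{\ge0}$, extended linearly, such that $\kappa(y)\le T$ and the following holds.

**(S)** For every neutral $m$ on $F(U)$, there is a neutral $m'$ with $\psi(m')=\psi(m)$ and $|m'|\le\kappa(|m|)\,y$.

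Indeed, consider the image under $\psi$ of the neutral vectors on $F(U)$. Give it the norm whose unit ball is
$$\{\psi(m):m\text{ neutral},\ |m|\le y\}.$$
By Auerbach's lemma, this space has a basis of at most $T$ unit vectors whose coordinate functionals $\alpha_i$ have norm $1$. For neutral $m$ we have $|\alpha_i(\psi(m))|\le\max_f|m_f|/y_f$. By the Hahn–Banach theorem, we can write
$$\alpha_i(\psi(m))=\sum_fa_i(f)m_f,\qquad\text{where }\sum_fy_f|a_i(f)|\le1.$$
Put $\kappa(f)=\sum_i|a_i(f)|$. The norm of $\psi(m)$ is at most $\sum_i|\alpha_i(\psi(m))|\le\kappa(|m|)$, which proves the claim.

Start with $U=U_0$ and define
$$U'=\{e\in U:\kappa(u_e)\le\ell^5\}.$$
By Markov's inequality, $|U\setminus U'|\le n^2/\ell^4$. If the points $\psi(u_e)$ with $e\in U'$ have a smaller affine hull than those with $e\in U$, replace $U$ by $U'$ and recompute $y,\kappa,U'$. This happens at most $T$ times.

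Fix the final $U,y,\kappa,U'$. The two affine hulls now agree, and $|U_0\setminus U'|\le n^2/\ell^3$. Every cell $f\in F(U')$ has $\kappa(f)\le\ell^5$.

We can therefore write $\psi(y)=\sum_i\lambda_i\psi(u_{e_i})$, with at most $T+1$ cells $e_i\in U'$ and $\sum_i\lambda_i=1$. Let $h=\lfloor k/2\rfloor$. Choose integers $n_i$ with $\sum_in_i=h$ and $|n_i-h\lambda_i|\le1$. Put
$$x_0=\sum_in_iu_{e_i},\qquad m_0=\sum_i(n_i-h\lambda_i)u_{e_i}.$$
Then $x_0$ is a $2h$-certificate, $m_0$ is neutral, and
$$\psi(x_0-hy)=\psi(m_0),\qquad\kappa(|m_0|)\le\ell^6.\tag{5}$$

### Step 3. Odd $k$

**Claim.** If $G/nG$ has odd order, there is a $1$-certificate $z$ on $F(U')$ with $\kappa(|z|)\le2\ell^6$.

*Proof.* For $v\in X$, choose a private cell $f_v'\in F(U')$ at $v$ of least $\kappa$-weight. By (F2), $\sum_v\kappa(f_v')\le\kappa(y)\le\ell$.

Define a homomorphism $\theta:\mathbb Z^V\to G$ by $\theta(v)=[v^\circ]$ for good $v$, and by requiring $\theta(\partial f_v')=0$ for $v\in X$. Then $\theta(b)=[b]$ for balanced $b$ on the good vertices. In particular, $\theta(\partial f)=0$ for $f\in H$.

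For $g\in G$, let $N(g)$ be the smaller of $\ell^6$ and
$$\inf\{\kappa(|m|):m\text{ is an integer neutral vector on }F(U')\text{ of value }g\}.$$
The function $N$ is symmetric and subadditive, and $N(0)=0$. It suffices to show that $N(\theta(\mathbf1))<\ell^6$. For then there is such an $m$ of value $\theta(\mathbf1)$ with $\kappa(|m|)<\ell^6$, and $z=m+\sum_vf_v'$ is the required certificate.

Call a vertex *cheap* if it lies in a cell of $U'$. All but $o(n)$ vertices are cheap. For $f\in F(U')$, the neutral vector $f-\sum_{v\in f\cap X}f_v'$ has value $\theta(\partial f)$. A cheap vertex $p$ shares at most one cell with each $v\in X$. Thus
$$\sum_{f\ni p}N(\theta(\partial f))\le\ell^5+\ell=:K.\tag{6}$$

By transferring a state, we can write any $g\in G$ as $\theta(c)-\theta(c')$ with $c,c'$ cheap columns. The same holds with cheap symbols. The sum of $\theta(\partial f)$ along column $c$ is $\theta(R)+n\theta(c)+\theta(S)$. Subtracting the sums for $c$ and $c'$, and using (6), gives $N(ng)\le2K$.

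Let $\bar G=G/nG$, and let $\bar N$ be the minimum of $N$ on each coset. We have shown that
$$N(g)\le\bar N(\bar g)+2K.\tag{7}$$

For nonnegative measures of mass $n$ on $\bar G$, let $\operatorname{dist}$ be the least cost of transporting one to the other, where moving unit mass from $g$ to $g'$ costs $\bar N(g-g')$. This distance is convex and translation invariant, and satisfies the triangle inequality.

Let $\nu$ be the sum of the unit masses at $\bar\theta(r)$, for $r\in R$. By (6), the cells of a cheap column $c$ transport the translate $\nu+\bar\theta(c)$ to the sum of the unit masses at $-\bar\theta(s)$, for $s\in S$, at cost at most $K$. Comparing two cheap columns gives
$$\operatorname{dist}(\nu,\nu+g)\le2K\qquad\text{for all }g\in\bar G.$$
Averaging over $g$, we find that $\nu$ is within $2K$ of the uniform measure of mass $n$.

Since $|\bar G|$ is odd, the map $g\mapsto2g$ preserves the uniform measure. It increases costs by a factor of at most $2$. The image of $\nu$ under this map is therefore within $4K$ of the uniform measure, and within $6K$ of $\nu$. By Birkhoff's theorem on doubly stochastic matrices, some permutation $\tau$ of $R$ satisfies
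$$\sum_{r\in R}\bar N\big(2\bar\theta(\tau r)-\bar\theta(r)\big)\le6K.$$
The arguments of $\bar N$ sum to $\bar\theta(R)$. So (7) gives $N(\theta(R))\le8K$.

The same argument applies to $C$, using cheap symbols, and to $S$, using cheap columns. Hence $N(\theta(\mathbf1))\le24K<\ell^6$. ∎

Put $a=(k/2)y$. If $k$ is even, take $x=x_0$ and $m_1=m_0$. If $k$ is odd, take $x=x_0+z$ and $m_1=m_0+z-y/2$. In either case $x$ is a $k$-certificate on $F(U)$, the vector $m_1$ is neutral, and (5) gives
$$\psi(x-a)=\psi(m_1),\qquad\kappa(|m_1|)=O(\ell^6).\tag{8}$$

### Step 4. Replacing $x$ by a set of cells

We first reserve cells for a final correction. For each $t\le T$ and each sign, choose $\ell^2$ simple neutral vectors on $F(U')$ of value $\pm\gamma_t$ and norm at most $3\ell$. Call them *correctors*.

By (R), the correctors can be chosen greedily with disjoint supports. Indeed, they use at most $6\ell^4$ cells, and avoiding these cells removes at most $18n\ell^4$ further elements of $U'$. Let $J$ be the union of their supports, and let $J^-$ be the set of their negative cells.

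For $v\in X$, let $P_v$ be the set of private cells at $v$ in $F(U')\setminus J$. These sets are disjoint. By (F1) and (F2), each has $y$-weight at least $1$. Let $\pi_v$ be the probability vector on $P_v$ proportional to $y$, so that $\pi_v\le y$. For any vector $q$ on $F(U)$, define
$$\widehat q=q-\sum_{v\in X}(\partial q)(v)\,\pi_v.$$
This vector is neutral, agrees with $q$ outside $P=\bigcup_vP_v$, and satisfies $\|\widehat q\|\le3\|q\|$.

*A fractional solution.* Let $d$ be the restriction of $J^--a$ to $J$. Then $\kappa(|\widehat d|)\le3|J|\ell^5=O(\ell^9)$. Apply (S) to $m_1-\widehat d$. By (8), we obtain a neutral $m$ with
$$\psi(m)=\psi(x-a-\widehat d),\qquad|m|\le O(\ell^9)\,y.$$
Its restriction $m_J$ to $J$ has norm $O(\ell^{13}/n)=o(1)$. Set
$$a'=a+\widehat d+m-\widehat{m_J}.$$
Then:

- $\partial a'=k$ on $X$;
- $a'$ agrees with the indicator of $J^-$ on $J$;
- $\|\psi(a'-x)\|_\infty=o(1)$;
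- $|a'-a|\le O(\ell^9)\,y$ outside $J$.

Since $\ell^9=o(k)$, we have $a'=(1+o(1))a$ coordinatewise outside $J$. By (F1) and $k\le n/2$, these entries lie in $[0,3/4+o(1)]$.

*Rounding.* Apply Lemma 4 to the coordinates of $a'$ in $F(U)\setminus(J\cup P)$, using the matrix with columns $(\partial f,\psi(\widehat f))$. These columns have norm $O(\ell)$. The resulting change $q$ satisfies
$$\|\partial q\|_\infty=O(\ell),\qquad\|\psi(\widehat q)\|_\infty=O(\ell).$$
Put $a''=a'+\widehat q$. This vector is $0/1$-valued outside $P$. On $P$ it differs from $a'$ by at most $O(\ell)y$, so its entries still lie in $[0,1]$. It has degree $k$ on $X$, so its sum on each $P_v$ is an integer.

Apply Lemma 4 again on $P$, preserving these sums and using the columns $(\partial f,\psi(f))$. We obtain a set $B_0$ with
$$B_0\cap J=J^-,\qquad\partial B_0=k\text{ on }X,\qquad\|\psi(B_0-x)\|_\infty=O(\ell).$$
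Its degree at a good vertex $v$ is at most $k(\partial y)(v)+|J|+O(\ell)=o(k)$.

*Correction.* The vector $B_0-x$ is integral and neutral. By (4), its value is an integer combination of the $\gamma_t$ with coefficients of absolute value at most $\ell^2$. Add correctors to $B_0$ to cancel this value.

Since $B_0\cap J=J^-$, the result is again a set, which we call $B$. We have $\partial(B-x)\in\Lambda$, so $B$ is a $k$-certificate. Degrees have changed by at most $|J|=o(k)$. This proves Proposition 9. ∎

## 5. Completing the plex

**Proposition 10.** Under the hypotheses of Proposition 9, $L$ has a $k$-plex.

*Proof.* Take $A^\pm$ from Proposition 8 and $B$ from Proposition 9. Put
$$d=k\mathbf1-\partial B-\partial A^-,\qquad H'=H\setminus(A^+\cup A^-).$$
Then $d\in\Lambda$, and $d(v)=(1-o(1))k$ at every good vertex.

We first find $x\in[0,1]^{H'}$ with $\partial x=d$. Let $\mathcal B$ be the space of balanced real vectors on the good vertices, with the supremum norm. For $b\in\mathcal B$ with class sum $\beta$, give each cell $\{r,c,s\}$ of $L$ the weight
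$$\frac{b_r+b_c+b_s}{n}-\frac{2\beta}{n^2}.$$
The weights through any vertex $v$ sum to exactly $b_v$. Each has absolute value at most $5\|b\|_\infty/n$.

Let $\Pi b$ be the restriction of these weights to $H'$. Only $o(n)$ cells are omitted at each good vertex. Hence the operator $\partial\Pi$ on $\mathcal B$ differs from the identity by $o(1)$ in norm, and the same holds for its inverse. The vector $x=\Pi(\partial\Pi)^{-1}d$ satisfies $\partial x=d$. Its entries on $H'$ are $(3-2+o(1))k/n$, so they lie in $[0,1]$.

We round $x$ using Lemma 4, with one constraint for the sum of $\partial x$ over each dyadic interval of the ordered set $V$. There are $\lambda=\lceil\log_2(3n)\rceil+1$ dyadic levels, so the columns have norm at most $3\lambda$. Every initial segment is a disjoint union of at most $\lambda$ dyadic intervals. We obtain a set $K_0\subseteq H'$ such that every initial sum of $d-\partial K_0$ has absolute value at most $6\lambda^2\le\ell^2$.

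Thus $d-\partial K_0$ is small and lies in $\Lambda$. By Proposition 8 it equals $\partial(D^+-D^-)$, with $D^\pm\subseteq A^\pm$. The disjoint union
$$B\cup K_0\cup(A^-\setminus D^-)\cup D^+$$
has degree $k$ at every vertex. ∎

**Proof of Theorem 1.** The complement of a $k$-plex is an $(n-k)$-plex, and the hypotheses are invariant under $k\mapsto n-k$. So assume $k\le n/2$. If $n$ is odd, then $G/nG$ has odd order, because it is annihilated by $n$. Proposition 10 therefore applies whenever $k$ is even or $n$ is odd. ∎

**Proof of Theorem 2.** Again assume $k\le n/2$. By Proposition 10, $G/nG$ has even order. So there is a surjective homomorphism $\chi:G\to\mathbb Z/2$. Label each good vertex $v$ by $\chi([v^\circ])$, and label $X$ arbitrarily. The labels sum to zero in every cell of $H$, and hence in all but $o(n^2)$ cells.

Some state $w$ has $\chi([w])=1$. Its transfers to the columns give a permutation of $C$ that reverses the labels of all but $o(n)$ columns. Each label therefore occurs on $(1/2+o(1))n$ columns. The same argument applies to the symbols and, after a further transfer, to the rows. ∎
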